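\documentclass[oneside,a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}

\begin{document}
\title[Ellipsoids and $G$-spaces]{On ellipsoids and the dimension of a
Busemann $G$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Busemann $G$-space is a proper geodesic space in which short segments
can be prolonged, and in only one way. A problem going back to Busemann
asks whether such a space must have finite dimension. In this paper we
prove that it must. We also prove that its small metric spheres are
topologically homogeneous, and that it has the disjoint disks property
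if its dimension is at least five. Consequently every $G$-space is an
ANR homology manifold, and Busemann's conjecture that it is a manifold
is reduced to the triviality of Quinn's resolution obstruction. The
geometric tool is the fact that the sublevel sets of
$d(p,\cdot)+d(q,\cdot)$ are star-shaped at both foci.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space with more than one point. Its open and
closed balls are written $B(o,r)$ and $\bar B(o,r)$. A point $y$ lies
{\it between} $x$ and $z$ if the three points are distinct and
$d(x,y)+d(y,z)=d(x,z)$. Following Busemann \cite{Bus}, $X$ is called a
{\it $G$-space} if
\begin{enumerate}
\item[(G1)] closed bounded subsets of $X$ are compact;
\item[(G2)] there is a point between any two distinct points;
\item[(G3)] every $o\in X$ has a radius $\rho(o)>0$ such that, for
distinct $x,y\in B(o,\rho(o))$, the point $y$ lies between $x$ and some
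point $z$;
\item[(G4)] if $y$ lies between $x$ and $z_i$ for $i=1,2$, and
$d(y,z_1)=d(y,z_2)$, then $z_1=z_2$.
\end{enumerate}
Complete Riemannian manifolds are the basic examples, but the axioms
involve neither coordinates nor curvature. Dimension will mean covering
dimension. An {\it ANR homology $n$-manifold} is a locally compact,
finite-dimensional absolute neighborhood retract with the integral local
homology of $\R^n$ at every point. A metric space has the {\it disjoint
disks property} if any two maps of the disk $D^2$ into it can be
uniformly approximated by maps with disjoint images.

Busemann conjectured that $G$-spaces are topological manifolds, and he
left open even whether their dimension is finite. When it is, the
following is known.

\begin{theorem}[Busemann \cite{Bus}, Krakus \cite{Kra}, Thurston
\cite{Thu}]\label{thm:known}
A $G$-space of finite dimension $n$ is an ANR homology $n$-manifold. If
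$n\le4$, it is a topological manifold.
\end{theorem}

Finiteness of the dimension has been proved under additional hypotheses
on the shape of metric balls.

\begin{theorem}[Berestovskii \cite{Ber},
Berestovskii--Halverson--Repov\v s \cite{BHR}]\label{thm:convex}
A $G$-space has finite dimension if its small balls are convex or, more
generally, if they are star-shaped at all points near their centers in a
locally uniform way.
\end{theorem}

Under a similar star-shapedness hypothesis it is shown in \cite{BHR}
that small metric spheres are homogeneous. Andreev \cite{And} proved
Busemann's conjecture for $G$-spaces of nonpositive curvature. For
general $G$-spaces, finite dimensionality and the disjoint disks
property are among the open questions discussed in the survey \cite{HR},
and we know of no earlier answer to either. In this paper we settle both,
using nothing beyond (G1)--(G4).

\begin{thma}[Finite dimensionality]
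Every Busemann $G$-space has finite dimension.
\end{thma}

\begin{thmb}[Homogeneity and general position]
Let $X$ be a Busemann $G$-space. Then its sufficiently small metric
spheres are homeomorphic to one another, and any two distinct points of
such a sphere are exchanged by a fixed point free involution of the
sphere.

Moreover, if $\dim X\ge5$, then $X$ has the disjoint disks property.
\end{thmb}

By Theorem~A, the dimension hypothesis can be dropped from
Theorem~\ref{thm:known}. Since invariance of domain holds in homology
manifolds \cite[V.16]{Bre}, we obtain the following.

\begin{theorem}\label{thm:domain}
Every $G$-space $X$ is an ANR homology manifold. In particular, every
continuous injection of an open subset of $X$ into $X$ is an open map.
\end{theorem}

To a connected ANR homology manifold $X$ of dimension at least five,
Quinn \cite{Qui} attached an integer $i(X)\in1+8\Z$. It equals $1$ if
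and only if $X$ has a resolution, that is, a proper cell-like map from a
manifold of the same dimension onto $X$. Theorems~A and B show that this
integer is all that remains of Busemann's conjecture.

\begin{theorem}\label{thm:quinn}
A $G$-space $X$ that is not a topological manifold has finite dimension
$n\ge5$ and satisfies $i(X)\ne1$. In particular, $X$ is a manifold as
soon as one point of $X\times\R^k$, for some $k\ge0$, has a Euclidean
neighborhood.
\end{theorem}

We do not know whether $i(X)\ne1$ can occur for a $G$-space, so the
manifold conjecture itself is not proved here.

Let us describe the idea of the proofs. For $p,q\in X$ put
$$F_{p;q}=d(p,\cdot)+d(q,\cdot).$$
The two-point versions of Klingenberg's lemma due to Innami, Shiohama
and Soga \cite{ISS} and to Xu \cite{Xu} rest on the observation that the
sublevel sets of $F_{p;q}$ are star-shaped at both $p$ and $q$. This
observation needs only the triangle inequality and the absence of
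branching, so it survives in a $G$-space. Ellipsoids thus have for free
a part of the property that is assumed of balls in
Theorem~\ref{thm:convex}. Passing from one focus to the other by way of
the ellipsoid identifies the directions at different points.

For Theorem~A we use only the continuity of this identification. It
yields a continuous family of vector fields on a Euclidean ball,
parametrized by a ball of $X$. The fields have a common nonzero index
$k$, and no two of them have a common zero. If $k=1$, such a family
bounds the dimension of its parameter space. The main difficulty is that
we cannot control $k$. We overcome it by a cyclic power construction
which, for a prime $\ell$, replaces $k$ by $(k^\ell-k)/\ell$. The
families are those of Dold's fibrewise index theory \cite{Dol}, and the
construction is a version with control of a power operation in stable
cohomotopy \cite{Seg}. Operations of this kind are also used to lower
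$\ell$-adic valuations in \cite{CSY}.

For Theorem~B we use both foci in an essential way. Chords through the
second focus give the involutions. Moving away from one focus and back
toward the other gives deformations of a small sphere that cross many
hypersurfaces. These deformations take the place of the extra line
factor in Daverman's general position arguments \cite[Section~26]{Dav}.

Theorem~A is proved in Section~2, and Theorems~B and \ref{thm:quinn} in
Section~3.

\section{Proof of the finite dimensionality}

Let $X$ be a $G$-space. Fix $o\in X$ and rescale the metric so that
$\rho(o)\ge100$. We recall some elementary consequences of the axioms
\cite[Chapter~I]{Bus}. Any two points $x,y\in X$ are joined by a
segment $[xy]$, which is unique if $x,y\in B(o,100)$. For
$x\in B(o,20)$, let us call a segment of length $40$ starting at $x$ a
{\it ray} from $x$. Every $y$ with $0<d(x,y)\le40$ lies on exactly one
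ray from $x$. By uniqueness and the Arzel\`a--Ascoli theorem, these
segments and rays depend continuously on $x$ and $y$.

Let $S$ be the unit sphere about $o$, and let
$C=S\times[0,\infty)/S\times\{0\}$ be the cone over $S$, with points
written $tv$. The rays from $o$ identify $\bar B(o,40)$ with the part
$t\le40$ of $C$. Let $\pi(tv)=v$ $(t>0)$ be the radial projection. For
$v\in S$, the ray from $v$ through $o$ meets $S$ again at a point $-v$.
The map $a(v)=-v$ is a continuous fixed point free involution of $S$.
For $v,w\in S$, the segment $[vw]$ contains $o$ only if $w=-v$, and
otherwise it projects to a path in $S$. In particular $S$ is compact and
locally contractible.

We begin with the form that the observation of \cite{ISS,Xu} takes in a
$G$-space.

\begin{lemma}\label{lem:ellipsoid}
Let $p,q\in\bar B(o,2)$ and $d(p,q)<c\le5$. Along every ray from $p$ or
from $q$ the function $F_{p;q}$ is nondecreasing, and the ray meets the
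ellipsoid
$$E_c(p,q)=\{F_{p;q}=c\}$$
in exactly one point. This point depends continuously on $p$, $q$, $c$
and the ray.
\end{lemma}

\begin{proof}
Let $\gamma$ be a ray from $p$, parametrized by arclength, and write
$F=F_{p;q}$. For $s<t$,
$$F(\gamma(t))-F(\gamma(s))=(t-s)+d(q,\gamma(t))-d(q,\gamma(s))\ge0.$$
Since $F(\gamma(0))<c\le F(\gamma(c))$, the value $c$ is attained.
Suppose that it is attained at $s<t$. Then $t\le c$, and both $q$ and
$\gamma(c)$ prolong $[\gamma(s)\gamma(t)]$ by the length $c-t$. By (G4)
we get $q=\gamma(c)$, which contradicts $d(p,q)<c$. Continuity follows
from uniqueness and compactness.
\end{proof}

Thus $E_c(p,q)$ is radially homeomorphic to the unit spheres about both
foci. It follows that small spheres about nearby points are
homeomorphic. Because $X$ is connected, all sufficiently small spheres
in $X$ are homeomorphic, and so are the closed balls that they bound.

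For distinct points $x\in\bar B(o,1)$ and $y\in\bar B(o,2)$, let
$e(x,y)$ be the point where the ray from $x$ through $y$ meets
$E_3(x,o)$. Put
$$\delta(x,y)=d(x,y)\,\pi(e(x,y))\in C,\qquad \delta(x,x)=o.$$
This map is a substitute for the difference $y-x$. It is continuous on
$\bar B(o,1)\times\bar B(o,2)$, and
\begin{equation}\label{eq:delta}
\delta(x,y)=o\iff x=y,\qquad\qquad \delta(o,y)=y.
\end{equation}

Next we find a nontrivial homology class in $S$. We write $\Sigma^j$ for
the $j$-fold unreduced suspension, and use two classical results.
\begin{enumerate}
\item[(T1)] For a compact locally contractible metric space, singular and
\v Cech cohomology agree, and each singular homology group is finitely
generated (\cite[II.17 and Chapter~III]{Bre},
\cite[Proposition~3F.12]{Hat}).
\item[(T2)] For a finite complex, the Hurewicz maps from stable homotopy
to reduced homology and from stable cohomotopy to reduced cohomology are
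isomorphisms after tensoring with $\Q$ \cite{Ser}.
\end{enumerate}

\begin{lemma}\label{lem:degree}
There are integers $j\ge1$, $N\ge2$ and maps
$g:\Sph^{N-1}\to\Sigma^jS$, $\theta:\Sigma^jS\to\Sph^{N-1}$ such that
$\theta\circ g$ has nonzero degree.
\end{lemma}

\begin{proof}
Let $\bar H$ be the quotient of $H^*(S;\F_2)$ by the span of $1$. We
first show that $\dim\bar H=1$.

Suppose that $\bar H=0$. Let $\omega\in H^1(S/a;\F_2)$ be the class of
the double covering $S\to S/a$. The Gysin sequence gives
$\omega^k\ne0$ for all $k$. But the compact space $S/a$ is covered by
finitely many open sets on which $\omega$ vanishes, so $\omega$ is
nilpotent. Hence $\bar H\ne0$.

For the upper bound we use the zero-divisor argument of \cite{Far}. The
open sets $U_1=\{(v,w)\,|\,w\ne-v\}$ and $U_2=\{(v,w)\,|\,w\ne v\}$
cover $S\times S$. Projecting the segments $[vw]$ and $[(-v)w]$ to $S$
shows that $\mathrm{pr}_1\simeq\mathrm{pr}_2$ on $U_1$ and
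$a\circ\mathrm{pr}_1\simeq\mathrm{pr}_2$ on $U_2$. So for
$\alpha,\beta\in H^*(S;\F_2)$ the two factors of the product
$$(\alpha\times1+1\times\alpha)\smile(a^*\beta\times1+1\times\beta)$$
vanish on $U_1$ and $U_2$ respectively, and the product is zero. By the
K\"unneth formula,
$$\alpha\otimes\beta=a^*\beta\otimes\alpha
\quad\text{in }\bar H\otimes\bar H.$$
Therefore any two nonzero elements of $\bar H$ are equal, and
$\dim\bar H=1$.

By (T1) the groups $\tilde H_m(S;\Z)$ are finitely generated. A cyclic
summand of even order would contribute $2$ to $\dim\bar H$, and one of
odd order contributes nothing. So there is an infinite cyclic summand,
and $\tilde H_m(S;\Q)\ne0$ for some $m\ge0$. A nonzero class in this
group is carried by a finite complex, and by (T1) it is detected by a
map to a finite nerve. Thus there are finite complexes $L,K$ and maps
$L\to S\to K$ whose composition is nonzero on $\tilde H_m(\,\cdot\,;\Q)$.
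By (T2), for large $j$ there are maps $\Sph^{m+j}\to\Sigma^jL$ and
$\Sigma^jK\to\Sph^{m+j}$ such that the composition
$$\Sph^{m+j}\to\Sigma^jL\to\Sigma^jS\to\Sigma^jK\to\Sph^{m+j}$$
has nonzero degree.
\end{proof}

In the next two lemmas $Z$ is an arbitrary compact contractible metric
space. A {\it family} on a smooth manifold $M$ without boundary is a
continuous map $\Theta:Z\times M\to TM$ such that each
$\Theta_x=\Theta(x,\cdot)$ is a vector field and the zero set of
$\Theta$ in $Z\times M$ is compact. The manifold need not be compact or
connected. The total Poincar\'e--Hopf index of $\Theta_x$ does not depend
on $x$, and we call it the {\it index} of the family. The family is
{\it $\varepsilon$-separating} if $\Theta_x$ and $\Theta_{x'}$ have no
common zero whenever $d(x,x')\ge\varepsilon$.

Let $I(Z)$ be the set of integers $k$ with the following property: there
is an $N$ such that, for every $\varepsilon>0$, some $N$-manifold carries
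an $\varepsilon$-separating family of index $k$. It is essential that
$N$ does not depend on $\varepsilon$.

We may always assume that the manifolds are open subsets of a Euclidean
space. Indeed, given $N'\ge2N+1$, embed $M$ in $\R^{N'}$ and let $r$ be
the projection of a tubular neighborhood onto $M$. The family
$\Theta_x(r(y))+(y-r(y))$ on this neighborhood has the same zeros and the
same index as $\Theta$.

\begin{lemma}\label{lem:power}
Either $I(Z)=\{0\}$ or $I(Z)=\Z$.
\end{lemma}

\begin{proof}
Bring two families to open subsets of the same Euclidean space. Their
disjoint union has the sum of the two indices, and changing the sign of
one component of a family changes the sign of its index. So $I(Z)$ is a
subgroup of $\Z$. We claim that for every prime $\ell$,
\begin{equation}\label{eq:power}
k\in I(Z)\ \Longrightarrow\ \frac{k^\ell-k}{\ell}\in I(Z).
\end{equation}
This proves the lemma. For if $I(Z)=k\Z$ with $k>1$ and $\ell$ divides
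$k$, then $\frac k\ell(k^{\ell-1}-1)$ is not a multiple of $k$.

Let $\Theta$ be an $\varepsilon$-separating family of index $k$ on an
open set $U\subset\R^N$. After shrinking $U$, we may assume that $\bar U$
is compact, that $\Theta$ is defined and continuous on $Z\times\bar U$,
and that it has no zero on $Z\times\partial U$. By compactness there is
$\mu>0$ such that
$$W=\{(x,y)\in Z\times\bar U\,|\,|\Theta_x(y)|\le\mu\}$$
lies in $Z\times U$ and satisfies
\begin{equation}\label{eq:separate}
(x,y),(x',y)\in W\ \Longrightarrow\ d(x,x')<\varepsilon.
\end{equation}
Choose $\eta>0$ such that $|\Theta_x(y)-\Theta_x(y')|\le\mu$ whenever
$x\in Z$, $y,y'\in\bar U$ and $|y-y'|\le\eta$.

For $\mathbf y=(y_1,\dots,y_\ell)\in U^\ell$ let $\bar y$ be the average
of the $y_i$. Define vector fields $P_x,Q_x$ on $U^\ell$ by their
components
$$P_x(\mathbf y)_i=\Theta_x(y_i),\qquad
Q_x(\mathbf y)_i=\frac1\ell\sum_{h=1}^\ell\Theta_x(y_h)+y_i-\bar y.$$
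The field $P_x$ has index $k^\ell$. The zeros of $Q_x$ are the points
$(y,\dots,y)$ with $\Theta_x(y)=0$. In the coordinates $\bar y$ and
$z=(y_i-\bar y)_i$, the field $Q_x$ reads
$(\frac1\ell\sum_h\Theta_x(\bar y+z_h),\,z)$. Near the zeros, scaling
$z$ to $0$ in the first entry deforms it to $(\Theta_x(\bar y),z)$
without changing the zeros. So $Q_x$ has index $k$.

Put
$\lambda(\mathbf y)=\max\{0,\,1-\eta^{-1}\max_{i,h}|y_i-y_h|\}$. For
$s\in[0,1]$, consider the vector field on $U^\ell\times\R$ given by
$$V^s_x(\mathbf y,t)=\bigl(tP_x(\mathbf y)+(1-t)Q_x(\mathbf y),\
t^2-t+s\lambda(\mathbf y)\bigr).$$
At each of its zeros we have
\begin{equation}\label{eq:zeros}
0\le t\le1\quad\text{and}\quad(x,y_i)\in W\ \text{ for all }i.
\end{equation}
The first assertion is clear, and so is the second if $t=0$ or $t=1$. If
$0<t<1$, then $\lambda(\mathbf y)>0$, so the $y_i$ are within $\eta$ of
one another. Adding the $\ell$ components of $tP_x+(1-t)Q_x=0$ gives
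$\sum_h\Theta_x(y_h)=0$. Hence $|\Theta_x(y_i)|\le\mu$ for all $i$.

By \eqref{eq:zeros} the zero set of the whole homotopy is compact, so the
index of $V^s_x$ does not depend on $s$. The zeros of $V^0_x$ lie in the
levels $t=1$ and $t=0$. Near these levels the field can be deformed to
$(P_x,t-1)$ and $(Q_x,-t)$ without changing the zeros. Thus the index is
$k^\ell-k$.

On the diagonal $\Delta\subset U^\ell$ we have $\lambda=1$, so $V^1_x$
has no zero on $\Delta\times\R$. The field $V^1_x$ is equivariant under
cyclic permutation of the $y_i$. Because $\ell$ is prime, this action of
$\Z/\ell$ is free off $\Delta$. Therefore $V^1$ descends to a family of
index $(k^\ell-k)/\ell$ on the manifold
$$\bigl((U^\ell\setminus\Delta)\times\R\bigr)\big/(\Z/\ell).$$
This family is $\varepsilon$-separating by \eqref{eq:separate} and
\eqref{eq:zeros}. The dimension $\ell N+1$ does not depend on
$\varepsilon$, and \eqref{eq:power} follows.
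\end{proof}

For the next lemma we recall Alexandroff's criterion
\cite[Theorems~VI.1 and VI.2]{HW}: a compact metric space has dimension
less than $m$ if and only if every map from it to $\R^m$ can be uniformly
approximated by maps that omit the origin.

\begin{lemma}\label{lem:dimension}
If $1\in I(Z)$, then $Z$ has finite dimension.
\end{lemma}

\begin{proof}
Fix $N\ge1$ such that for every $\varepsilon>0$ there is an
$\varepsilon$-separating family of index $1$ on an open subset of $\R^N$.
We show that $\dim Z\le2N+1$. Let
$(\varphi_1,\varphi_2):Z\to\R^{N+1}\times\R^{N+1}$ be a map and let
$\eta>0$. Choose $\varepsilon>0$ such that $d(x,x')<\varepsilon$ implies
$|\varphi_2(x)-\varphi_2(x')|<\eta$. Let $\Theta$ be an
$\varepsilon$-separating family of index $1$ on an open set
$U\subset\R^N$.

Take a continuous function $\chi\ge0$ with compact support in $U$ that is
positive at the zeros of all $\Theta_x$. Set $\Psi_x=\Theta_x/\chi$ where
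$\chi>0$, and $\Psi_x=\infty$ elsewhere. This defines a continuous map
$\Psi:Z\times\Sph^N\to\Sph^N$, where $\Sph^N=\R^N\cup\{\infty\}$. Each
$\Psi_x$ has degree $1$, and $\Psi_x^{-1}(0)$ is the zero set of
$\Theta_x$. Since $Z$ is contractible, Hopf's degree theorem gives a
homotopy $\Psi^s$ with $\Psi^0=\Psi$ and $\Psi^1_x=\mathrm{id}$ for all
$x$.

Now regard $\Sph^N$ as the unit sphere of $\R^{N+1}$, and let
$b\in\Sph^N$ be the point corresponding to $0\in\R^N$. Define a
continuous map $\Phi:Z\times\R^{N+1}\to\R^{N+1}$ by
$$\Phi_x(ry)=r\,\Psi_x^{\min\{1,|r-1|\}}(y),\qquad r\ge0,\ y\in\Sph^N.$$
Each $\Phi_x$ preserves the norm and is the identity for $r\ge2$. Hence
it moves points by at most $4$. Moreover, $\Phi_x(z)=b$ exactly when
$z\in\Sph^N$ and $z$ is a zero of $\Theta_x$. Put
$$z(x)=b+\eta^{-1}\varphi_1(x),\qquad
\tilde\varphi_1(x)=\eta\bigl(\Phi_x(z(x))-b\bigr),\qquad
Z_0=\tilde\varphi_1^{-1}(0).$$
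Then $|\tilde\varphi_1-\varphi_1|\le4\eta$. For $x\in Z_0$, the point
$z(x)$ lies in $\Sph^N$ and is a zero of $\Theta_x$. So the fibers of
$z|_{Z_0}:Z_0\to\Sph^N$ have diameter less than $\varepsilon$.

Cover the compact set $z(Z_0)$ by finitely many open sets whose preimages
in $Z_0$ have diameter less than $\varepsilon$. A subordinate partition
of unity gives a map $\psi:z(Z_0)\to\R^{N+1}$ with
$|\psi\circ z-\varphi_2|<\eta$ on $Z_0$. Because $\dim z(Z_0)\le N$, we
may perturb $\psi$ so that it omits $0$ and the inequality still holds.
By the Tietze theorem, $\psi\circ z$ extends from $Z_0$ to a map
$\tilde\varphi_2:Z\to\R^{N+1}$ with
$|\tilde\varphi_2-\varphi_2|\le\eta$. The map
$(\tilde\varphi_1,\tilde\varphi_2)$ omits the origin and is within
$5\eta$ of $(\varphi_1,\varphi_2)$. Alexandroff's criterion now gives
$\dim Z<2N+2$.
\end{proof}

We can now combine the lemmas.

\begin{proof}[Proof of Theorem~A]
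Let $Z=\bar B(o,1)$, which is compact and contractible. Let $g$ and
$\theta$ be the maps of Lemma~\ref{lem:degree}. Define the norm of
$(tv,\xi)\in C\times\R^j$ to be $(t^2+|\xi|^2)^{1/2}$. Then
$C\times\R^j$ is the cone over its unit sphere $\Sigma^jS$. Extend $g$
and $\theta$ radially to norm-preserving maps
$$g=(g_1,g_2):\R^N\to C\times\R^j,\qquad \theta:C\times\R^j\to\R^N.$$
If $|y|<2$, then $g_1(y)\in B(o,2)$. So for $x\in Z$ and $|y|<2$ we may
define
$$\Theta_x(y)=\theta\bigl(\delta(x,g_1(y)),\,g_2(y)\bigr).$$
By \eqref{eq:delta}, $\Theta_x(y)=0$ if and only if $g(y)=(x,0)$. In that
case $|y|=d(o,x)\le1$, so the zero set is compact. A zero $y$ determines
$x$, so $\Theta$ is $\varepsilon$-separating for every $\varepsilon>0$.
By \eqref{eq:delta} again, $\Theta_o=\theta\circ g$, whose index is
nonzero.

Hence $I(Z)\ne\{0\}$. Lemma~\ref{lem:power} gives $1\in I(Z)$, and
Lemma~\ref{lem:dimension} gives $\dim Z<\infty$. As noted after
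Lemma~\ref{lem:ellipsoid}, all small closed balls of $X$ are homeomorphic
to $Z$. Countably many of them cover $X$, so $\dim X=\dim Z$ by the sum
theorem \cite[Theorem~III.2]{HW}.
\end{proof}

\section{Proof of the homogeneity and the disjoint disks property}

We keep the notation of Section~2. The first lemma describes the effect
on $S$ of moving between confocal ellipsoids.

\begin{lemma}\label{lem:deform}
For every $u\in S$ there are a continuous function $f=f_u:S\to[1,2]$ and
a continuous family of maps $h_t:S\to S$, $|t|\le1$, with
$h_0=\mathrm{id}$, such that
\begin{enumerate}
\item[$(\ref{lem:deform}.1)$] $f^{-1}(2)=\{u\}$ and $f^{-1}(1)=\{-u\}$;
\item[$(\ref{lem:deform}.2)$] if $v\ne\pm u$ and $t\ne0$, then
$f(h_t(v))-f(v)$ is nonzero and has the sign of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E_c=E_c(o,u)$, and define $f(v)$ by the condition $f(v)v\in E_3$.
Let $\Gamma=d(o,\cdot)-d(u,\cdot)$. Then $|\Gamma|\le1$, and
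$\Gamma=2d(o,\cdot)-3$ on $E_3$. On $E_3$ the equality $\Gamma=1$ holds
only at $2u$, and $\Gamma=-1$ only at $-u$. This gives
$(\ref{lem:deform}.1)$.

Let $x=f(v)v$. Let $x'$ be the point of $E_{3+t}$ on the ray from $o$
through $x$, and let $x''$ be the point of $E_3$ on the ray from $u$
through $x'$. Put $h_t(v)=\pi(x'')$. By Lemma~\ref{lem:ellipsoid} this is
continuous in $(t,v)$.

If $t>0$, the first move is away from $o$ and the second is toward $u$.
The triangle inequality gives $\Gamma(x)\le\Gamma(x')\le\Gamma(x'')$.
If $\Gamma(x)=\Gamma(x')$, then $x$ lies between $x'$ and $u$ as well as
between $x'$ and $o$. So $o$ and $u$ both lie beyond $x$ on the ray from
$x'$ through $x$. Hence $|\Gamma(x)|=d(o,u)=1$, that is, $v=\pm u$.

If $t<0$, both inequalities are reversed. In this case
$\Gamma(x)=\Gamma(x')$ puts $o$ and $u$ on the ray from $x$ through $x'$,
and again $v=\pm u$.
\end{proof}

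In the next two lemmas we assume that $n=\dim X\ge5$. By Theorems~A and
\ref{thm:known}, $X$ is an ANR homology $n$-manifold. Since
$B(o,40)\setminus\{o\}$ is homeomorphic to $S\times\R$, the sphere $S$ is
a compact ANR homology $(n-1)$-manifold. The local homology of $X$ at $o$
shows that $S$ has the homology of $\Sph^{n-1}$. Let $A\subset S$ be
closed with $\dim A\le1$, and let $U\subset S$ be open. Alexander duality
\cite[V.9]{Bre} gives
\begin{equation}
H_i(U,U\setminus A)\cong\check H_c^{\,n-1-i}(U\cap A)=0
\quad\text{for }i\le2.\tag{$*$}
\end{equation}

\begin{lemma}\label{lem:level}
Let $f=f_u$, $1<c<2$ and $Y=f^{-1}(c)$. Then
\begin{enumerate}
\item[$(\ref{lem:level}.1)$] the sets $\{f>c\}$ and $\{f\le c\}$ are
connected, and $Y$ is arcwise connected;
\item[$(\ref{lem:level}.2)$] if $A\subset Y$ is closed and $\dim A\le1$,
then every map $D^2\to S$ can be uniformly approximated by maps into
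$S\setminus A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H_+=\{f\ge c\}$ and $H_-=\{f\le c\}$. On each component of $H_+$ the
function $f$ attains a maximum, and by $(\ref{lem:deform}.2)$ it can do
so only at $u$. So $H_+$ is connected, and similarly $H_-$ is connected.
The set $\{f>c\}$ is an increasing union of sets of the form
$\{f\ge c'\}$, so it is connected too. Since $H^1(S;\Z)=0$, the
Mayer--Vietoris sequence in \v Cech cohomology shows that
$Y=H_+\cap H_-$ is connected.

We need two local properties. Let $y\in Y$, let $U$ be an open
neighborhood of $y$ in $S$, and let $A$ be as in $(\ref{lem:level}.2)$,
possibly empty.
\begin{enumerate}
\item[(P)] There is an open neighborhood $U'\subset U$ of $y$ such that
$U'\cap H_\pm$ can be contracted to a point in $U$ by a homotopy that
lies in $H_\pm\setminus Y$ at all positive times.
\item[(Q)] There is an open neighborhood $U'\subset U$ of $y$ such that
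any two points of $(U'\cap Y)\setminus A$ are joined by a path in
$(U\cap Y)\setminus A$.
\end{enumerate}

To prove (P) for $H_+$, choose $t_0>0$ such that $h_t(y)\in U$ for
$0\le t\le t_0$. The point $h_{t_0}(y)$ lies in the open set
$U\cap\{f>c\}$, so it has a neighborhood $O$ that is contractible in this
set. Choose $U'$ so small that $h_t(U')\subset U$ for $0\le t\le t_0$ and
$h_{t_0}(U')\subset O$. Now apply $h_t$ and then contract $O$. For $H_-$
use negative $t$.

To prove (Q), choose an open neighborhood $U_1$ of $y$ that is
contractible in $U$. By $(*)$ the map $H_1(U\setminus A)\to H_1(U)$ is
injective. So every loop in $U_1\setminus A$ is null-homologous in
$U\setminus A$. Let $U'$ be given by (P) for $U_1$, and let
$y_0,y_1\in(U'\cap Y)\setminus A$. By (P) there are paths $\alpha_\pm$
from $y_0$ to $y_1$ in $U_1\cap H_\pm$ that meet $Y$ only at their
endpoints.

Suppose that $(U\cap Y)\setminus A$ is the disjoint union of relatively
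closed sets $Y_0\ni y_0$ and $Y_1\ni y_1$. Choose a continuous function
$\psi:U\setminus A\to[0,1]$ equal to $0$ on $Y_0$ and to $1$ on $Y_1$.
The map to the circle $\R/2\Z$ given by $\psi$ on $H_+$ and by $-\psi$ on
$H_-$ is continuous on $U\setminus A$. It has degree $1$ on the loop
$\alpha_+\alpha_-^{-1}$, which is impossible. Hence $y_0$ and $y_1$ lie
in the same quasi-component of $(U\cap Y)\setminus A$.

With $A=\emptyset$, this shows that the quasi-components of open subsets
of $Y$ are open. So $Y$ is locally connected. Being a compact connected
metric space, it is then arcwise connected and locally arcwise connected.
In particular the quasi-components of its open subsets are path
components. This proves (Q) and $(\ref{lem:level}.1)$.

Next we show that small loops in $S\setminus A$ bound small disks in
$S\setminus A$. Let $y\in A$ and let $U_0$ be an open neighborhood of
$y$. Choose $U$ by (P) for $U_0$, and then $U'$ by (Q) for $U$. Let
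$\sigma$ be a loop in $U'\setminus A$. If $\sigma$ misses $Y$, it lies in
$H_+$ or in $H_-$, and it contracts in $U_0\setminus A$ by (P).

Otherwise, divide the parameter circle into short closed intervals. In
each interval that meets $\sigma^{-1}(Y)$, mark the first and the last
point of $\sigma^{-1}(Y)$. The marked points cut $\sigma$ into finitely
many paths with endpoints in $Y$. Each of these either lies in one of
$H_\pm$ or is short. Recall that $Y$ is compact and locally arcwise
connected, and that $S$ is compact and locally contractible. So if the
subdivision is fine enough, each short path is homotopic in
$U'\setminus A$, relative to its endpoints, to a path in $Y$.

We may therefore assume that $\sigma$ is a finite product of paths, each
lying in $H_+$ or in $H_-$ and having its endpoints in
$(U'\cap Y)\setminus A$. By (Q) these endpoints can be joined to one of
them by paths in $(U\cap Y)\setminus A$. Thus $\sigma$ is homotopic in
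$U\setminus A$ to a product of loops, each lying in
$(U\cap H_+)\setminus A$ or in $(U\cap H_-)\setminus A$. By (P), each of
these loops contracts in $U_0\setminus A$.

Finally, let a map $D^2\to S$ be given and triangulate $D^2$ finely. By
$(*)$ for $i=0,1$, the set $A$ is nowhere dense and separates no
connected open set. So the vertices and then the edges can be moved off
$A$ by a small change. The boundary of each triangle is then a small loop
in $S\setminus A$. By the above and the compactness of $S$, it bounds a
small disk in $S\setminus A$. This proves $(\ref{lem:level}.2)$.
\end{proof}

\begin{lemma}\label{lem:arcdisk}
Any two maps $\alpha:[0,1]\to S$ and $\beta:D^2\to S$ can be uniformly
approximated by maps with disjoint images.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$. By $(\ref{lem:deform}.1)$, for each $u\in S$ there
is $c_u\in(1,2)$ such that $\{f_u\ge c_u\}$ has diameter less than
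$\varepsilon$. Choose a minimal finite cover of $S$ by the open sets
$\{f_u>c_u\}$. Subdivide $[0,1]$ so that $\alpha$ maps the $k$-th
subinterval into a member $V_k$ of this cover. Let $Y_k$ be the
corresponding level set, so that $\partial V_k\subset Y_k$.

We claim that $Y_k\cap Y_{k+1}\ne\emptyset$. We may assume that
$V_k\ne V_{k+1}$. These two sets intersect, and by minimality neither
contains the other. They do not cover $S$, which has diameter $2$. Hence
each of the connected sets $V_k$ and $S\setminus V_k$ meets both
$V_{k+1}$ and its complement, and so meets $Y_{k+1}$. Since $Y_{k+1}$ is
connected, it meets $\partial V_k\subset Y_k$.

By $(\ref{lem:level}.1)$ we can now replace $\alpha$ by a path that maps
the $k$-th subinterval onto an arc or a point of $Y_k$. The new path is
within $\varepsilon$ of $\alpha$. By $(\ref{lem:level}.2)$ we can move
$\beta$ off these finitely many sets one after another. Each move can be
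taken so small that it preserves the disjointness already obtained.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We saw after Lemma~\ref{lem:ellipsoid} that all small spheres are
homeomorphic, so it suffices to construct the involutions on $S$. Let
$v,w\in S$ be distinct, let $q$ be the midpoint of $[vw]$, and put
$c=1+\frac12d(v,w)$. Then $d(o,q)\le c\le2$. If $d(o,q)=c$, then $o$
prolongs $[qv]$ and so lies beyond $v$ on the ray from $w$ through $v$.
This would give $d(w,o)>1$. Hence $d(o,q)<c$, and
Lemma~\ref{lem:ellipsoid} applies to $E=E_c(o,q)$, which contains $v$ and
$w$.

For $x\in E$, the prolongation of $[xq]$ beyond the focus $q$ meets $E$
in exactly one point $x^*$. The map $x\mapsto x^*$ is a continuous fixed
point free involution of $E$, and $v^*=w$. Radial projection from the
other focus is a homeomorphism $\pi:E\to S$ that fixes $v$ and $w$. It
carries this involution to the required one.

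Now let $\dim X\ge5$. Daverman \cite[Section~26]{Dav} proved that if a
locally compact ANR has the property in Lemma~\ref{lem:arcdisk}, then its
product with $\R$ has the disjoint disks property. So
$B(o,40)\setminus\{o\}\cong S\times\R$ has that property. As $o$ varies,
open sets of this kind cover $X$. Given two disks in $X$, triangulate
them so finely that any two triangles whose images meet are mapped into
one such open set. Separate these pairs one at a time. Each small change
extends to the whole disk by the homotopy extension property of the ANR
$X$, and it can be taken so small that disjoint pairs remain disjoint.
Thus $X$ has the disjoint disks property.
\end{proof}

It remains to derive Theorem~\ref{thm:quinn}.

\begin{proof}[Proof of Theorem~\ref{thm:quinn}]
By Theorem~A, $n=\dim X$ is finite. By Theorem~\ref{thm:known}, $X$ is an
ANR homology $n$-manifold, and it is a manifold if $n\le4$. Let $n\ge5$
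and $i(X)=1$. Then $X$ has a resolution \cite{Qui}, and it has the
disjoint disks property by Theorem~B. By Edwards' theorem (see
\cite{Dav}, and \cite{DH} for $n=5$), a resolvable ANR homology
$n$-manifold with $n\ge5$ and the disjoint disks property is a manifold.

For the last assertion, Quinn's invariant is unchanged by taking a
product with $\R^k$ and by passing to a nonempty connected open subset
\cite{Qui}. So a Euclidean open subset of $X\times\R^k$ forces $i(X)=1$.
\end{proof}

\end{document}
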